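\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Nb}{\operatorname{Nb}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{\texttt{arXiv:#1}}}

\title{Weakly norming graphs are reflection graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $G$ without isolated vertices and a bounded measurable symmetric function $h$ on $[0,1]^2$, put
\[
  t_G(h) \; = \; \int \prod_{\{u,v\} \in E(G)} h(x_u,x_v) \prod_{v\in V(G)} dx_v \: .
\]
We prove that $t_G(|h|)^{1/|E(G)|}$ is a norm only if $G$ is a reflection graph. The converse is a theorem of Conlon and Lee, so this completes the classification of weakly norming graphs. We also classify the norming graphs, for which the two conjectured descriptions both need a correction. Our main lemma proves the positive graph conjecture as well: $t_G(h)\geq 0$ for all $h$ if and only if $G$ consists of two copies of a graph glued along an independent set.
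\end{abstract}

\vspace{0.4cm}

\noindent
Write $\cK$ for the space of bounded measurable real functions on $[0,1]^2$, $\cH$ for its subspace of symmetric functions, and $\cH_+$ for the cone of nonnegative members of $\cH$. All our graphs are finite and simple, and have at least one edge. A graph $G$ has \emph{homomorphism density}
\[
  t_G(h) \; = \; \int \prod_{\{u,v\} \in E(G)} h(x_u,x_v) \prod_{v\in V(G)} dx_v
\]
in $h\in\cH$. We call $G$ \emph{norming} when $|t_G(h)|^{1/|E(G)|}$ is a semi-norm on $\cH$, and \emph{weakly norming} when $t_G(|h|)^{1/|E(G)|}$ is a norm. The first property implies the second, and the second forces $G$ to be bipartite. The problem of describing these two classes goes back to Lov\'asz \cite{Lovasz} and Hatami \cite{Hatami}.

The known examples come from finite reflection groups. Let $W$ be such a group, let $S$ be its set of simple reflections, and let $W_I$ denote the subgroup generated by $I\subseteq S$. For $S_1,S_2\subseteq S$, the corresponding \emph{reflection graph} has the parts $W/W_{S_1}$ and $W/W_{S_2}$ and the edges $\{wW_{S_1},wW_{S_2}\}$, $w\in W$. It is \emph{stable} if $S_1\cap S_2=\emptyset$. Conlon and Lee \cite{CL} showed that reflection graphs are weakly norming and that stable ones are norming. Their proof uses automorphisms of the following kind. An automorphism $\sigma$ of order two is a \emph{cut involution} if the vertex set has a partition $L\cup F\cup R$, where $F$ is the set of fixed vertices, $\sigma(L)=R$, and no edge joins $L$ to $R$. It is a \emph{stable involution} if, in addition, $F$ is independent.

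Much less was known in the other direction. Sidorenko \cite{Sidorenko} proved that weakly norming graphs are edge-transitive, a condition which is not sufficient, by a result of Kr\'al', Martins, Pach and Wrochna \cite{KMPW}. Conlon and Lee \cite[Conjectures 6.1 and 6.2]{CL} conjectured that the exact condition is edge-transitivity under the group generated by cut involutions. We prove both halves of this conjecture, and show that there are no examples besides theirs.

\begin{theorem}\label{th:weak}
For a connected bipartite graph $G$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $G$ is weakly norming;
\item[\rm(ii)] the cut involutions of $G$ generate an edge-transitive group;
\item[\rm(iii)] $G$ is a reflection graph.
\end{enumerate}
Consequently, a graph without isolated vertices is weakly norming if and only if it is a reflection graph.
\end{theorem}

There are two conjectures about norming graphs. One says that they are exactly the graphs which are edge-transitive under the group generated by stable involutions \cite[Conjecture 6.3]{CL}. The other, due to Conlon (see \cite[Section 1]{LS}), says that they are stable reflection graphs. Lee and Sidorenko \cite{LS} gave evidence for both, and showed that many reflection graphs are not norming. It turns out that both conjectures fail, but only because of \emph{twins}, that is, vertices with the same neighborhood.

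Let $G$ be a connected bipartite graph with parts $A$ and $B$. Contracting each class of twins to a vertex gives a twin-free graph $G^\circ$. We write $G^\circ[a,b]$ for the graph obtained from $G^\circ$ by replacing each vertex of the first part with $a$ twins, and each vertex of the second part with $b$ twins.

\begin{theorem}\label{th:norming}
For a connected bipartite graph $G$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $G$ is norming;
\item[\rm(ii)] the stable involutions of $G$ generate an edge-transitive group, and every twin class has size $1$ or even size;
\item[\rm(iii)] $G=G^\circ[a,b]$, and there is a stable reflection graph $G^\circ[a^*,b^*]$ such that each of the pairs $(a,a^*)$ and $(b,b^*)$ either equals $(1,1)$ or consists of two even numbers.
\end{enumerate}
\end{theorem}

Explicit counterexamples to the two conjectures are given at the end of the paper.

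The main difficulty is to produce a cut involution from an inequality. The same difficulty lies behind the \emph{positive graph conjecture} of Antol\'in Camarena, Cs\'oka, Hubai, Lippner and Lov\'asz \cite{ACHLL}. They verified it for trees and for small graphs, and Conlon, Lee and Versteegen \cite{CLV} proved its consequence that a connected positive graph has a vertex of even degree (see also \cite[Section 3.2]{GW}). Our main lemma contains the whole conjecture.

\begin{theorem}\label{th:positive}
A graph $G$ satisfies $t_G(h)\geq 0$ for all $h\in\cH$ if and only if it has a stable involution.
\end{theorem}

The proofs rely on the following results from \cite{GHL}, \cite{Hatami}, \cite{CL} and \cite{Humphreys}. The first one reduces the classification to connected graphs.

\begin{theorem}[{\cite[Theorem 1.2]{GHL}}]\label{th:components}
A graph without isolated vertices is (weakly) norming exactly when its components are copies of a single (weakly) norming graph.
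\end{theorem}

If $G$ has $k$ edges, let $t_G(h_1,\ldots,h_k)$ be the integral in which the $l$-th edge carries the function $h_l$.

\begin{theorem}[{\cite[Theorem 2.8]{Hatami}, see also \cite[Lemma 3.1]{GHL}}]\label{th:Holder}
The inequality
\[
  |t_G(h_1,\ldots,h_k)|^k \; \leq \; \prod_{l=1}^k |t_G(h_l)|
\]
holds for all $h_l\in\cH_+$ if $G$ is weakly norming, and for all $h_l\in\cH$ if $G$ is norming.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{CL}}]\label{th:CL}
Every reflection graph is weakly norming.
\end{theorem}

\begin{theorem}[{\cite[Chapter 1 and Section 6.3]{Humphreys}}]\label{th:Coxeter}
Let $W$ be a finite group generated by a set of reflections of a Euclidean space which is closed under conjugation in $W$. Fix a fundamental chamber, with simple reflections $S$.
\begin{enumerate}
\item[\rm(a)] The given set contains all reflections of $W$, and each of them is conjugate to a member of $S$.
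\item[\rm(b)] $W$ is presented by the generators $S$ and the relations $(ss')^{m(s,s')}=1$, where $m(s,s')$ is the order of $ss'$.
\item[\rm(c)] The closed fundamental chamber meets each orbit exactly once. The stabilizers of its points are the subgroups $W_I$, $I\subseteq S$. The stabilizer of any point is generated by reflections.
\item[\rm(d)] The simple roots are linearly independent, and $W_I\cap W_{I'}=W_{I\cap I'}$. If $I$ is connected in the Coxeter diagram, then $W_I$ acts irreducibly on the span of the simple roots of $I$.
\end{enumerate}
\end{theorem}

Some of our tools are borrowed too. Tensor powers are used to isolate one term of a sum in \cite{Hatami,LS}, and homomorphisms which cover each edge an even number of times appear in \cite{ACHLL}. The proof of edge-transitivity in \cite{Sidorenko} compares first-order terms near a case of equality in Theorem~\ref{th:Holder}, and second derivatives of $t_G$ are studied in \cite{KMPW,LSch}. The new point is that a comparison of second-order terms turns one positivity statement into a finer one, so that it can be iterated.

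\medskip

Throughout, $\cF$ stands for either $\cH_+$ or $\cH$. As in \cite{Sidorenko}, a function is \emph{separated from zero} if it has a positive lower bound. An \emph{arc} is an edge with an orientation. To place $g\in\cK$ on the arc $(u,v)$ means to use $g(x_u,x_v)$ as the factor of the edge $\{u,v\}$ in the integrand. The tensor product $(g\otimes g')((x,x'),(y,y'))=g(x,y)g'(x',y')$ is viewed as a member of $\cK$ through a measure-preserving map $[0,1]\to[0,1]^2$. Tuples are tensored coordinatewise, and all the densities below are multiplicative under $\otimes$.

A \emph{marking} of $G$ is a list $M=((c_1,d_1),\ldots,(c_r,d_r))$, $r\geq 0$, of pairs of arcs whose $2r$ underlying edges are distinct. These edges are \emph{marked}. For $z=(f,g_1,\ldots,g_r)\in\cH\times\cK^r$, let $t_M(z)$ be the integral with $g_i$ placed on both $c_i$ and $d_i$, and with $f$ on all unmarked edges. The marking is \emph{$\cF$-positive} if $t_M\geq 0$ on $\cF\times\cK^r$.

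\begin{lemma}\label{th:dominant}
Let $M_1,\ldots,M_m$, $m\geq 1$, be markings of $G$ with $r$ pairs each, and suppose that $\sum_j\lambda_j t_{M_j}\geq 0$ on $\cF\times\cK^r$, where all $\lambda_j>0$. Then some $M_j$ is $\cF$-positive. Moreover, $j$ can be chosen in any set $I$ such that $\max_{j\in I}|t_{M_j}(z)|=\max_{j}|t_{M_j}(z)|$ whenever $f$ is separated from zero.
\end{lemma}

\begin{proof}[\bf Proof]
Let $P_1,P_2,\ldots$ be the distinct functionals among the $t_{M_j}$. They are polynomials on every finite-dimensional subspace of $\cH\times\cK^r$, and take the value $1$ when all the functions equal $1$. Hence $Q=\prod_i P_i\prod_{i<l}(P_i^2-P_l^2)$ is not identically zero. Choose $z$ with $Q(z)\neq 0$. Adding a suitable large constant to $f$, we may assume that $f$ is separated from zero. The numbers $|P_i(z)|$ are distinct and nonzero. Let $|P_1(z)|$ be the largest; then $P_1=t_{M_j}$ for some $j\in I$. For any $y\in\cF\times\cK^r$, evaluate the given inequality at $y\otimes z^{\otimes 2q}$, divide by $P_1(z)^{2q}$, and let $q\to\infty$. This gives $P_1(y)\geq 0$.
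\end{proof}

The next statement is our main lemma.

\begin{lemma}\label{th:main}
Let $M$ be an $\cF$-positive marking of $G$, where $r\geq 1$ or $\cF=\cH$. Then $G$ has a cut involution $\sigma$ with $\sigma(c_i)=d_i$ for all $i$. If $\cF=\cH$, then $\sigma$ can be chosen stable.
\end{lemma}

\begin{proof}[\bf Proof]
We may assume that no pair can be appended to $M$ without losing $\cF$-positivity. Call an edge \emph{signed} if it is marked or if $\cF=\cH$. There is at least one signed edge. Let $\cE$ be the set of homomorphisms $G\to G$ which send unmarked edges to unmarked edges, and send the set of arcs $\{c_i,d_i\}$ into itself for every $i$. We say that $\phi\in\cE$ is \emph{even} (\emph{odd}) if every signed edge has an even (odd) number of preimages. The identity is odd.

A \emph{decoration} $\omega$ assigns to every arc $(u,v)$ a function $\omega_{uv}\in\cK$, so that $\omega_{vu}(y,x)=\omega_{uv}(x,y)$, and $\omega_{uv}\geq 0$ if the edge $\{u,v\}$ is not signed. For $\phi\in\cE$, put
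\[
  t^\phi(\omega) \; = \; \int\prod_{\{u,v\}\in E(G)}\omega_{\phi(u)\phi(v)}(x_u,x_v)\prod_v dx_v \: ,
\]
and write $t(\omega)$ when $\phi$ is the identity.

\smallskip
\emph{Step 1: even maps dominate.}
Divide $[0,1]$ into $n=|V(G)|$ equal intervals $I_v$, $v\in V(G)$. Given $\omega$, let $f$ be a rescaled copy of $\omega_{uv}$ on $I_u\times I_v$ if $\{u,v\}$ is an unmarked edge, and $0$ elsewhere. Let $g_i$ be a rescaled copy of $\omega_{uv}$ on $I_u\times I_v$ if $(u,v)\in\{c_i,d_i\}$, and $0$ elsewhere. Then $f\in\cF$, and so
\[
  \sum_{\phi\in\cE}t^\phi(\omega) \; = \; n^n\, t_M(f,g_1,\ldots,g_r) \; \geq \; 0 \: .
\]
Apply this inequality after multiplying the function on each signed edge $e$ by a sign $\xi_e=\pm1$. Multiply it by $1-\prod_e\xi_e\geq 0$, and average over all choices of the signs. We get
\[
  \sum_{\phi\text{ even}}t^\phi(\omega) \; \geq \; \sum_{\phi\text{ odd}}t^\phi(\omega) \: .
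\]
For the decoration $\omega^{\otimes 2q}$, all terms are nonnegative, so $t(\omega)^{2q}\leq\sum_{\phi\text{ even}}t^\phi(\omega)^{2q}$. In particular, even maps exist. Letting $q\to\infty$, we obtain
\begin{equation}\label{eq:max}
  |t(\omega)| \; \leq \; \max_{\phi\text{ even}}|t^\phi(\omega)| \: .
\end{equation}

\smallskip
\emph{Step 2: a H\"older-type inequality.}
Let $\Omega$ be the set of decorations with $t^\phi(\omega)\neq 0$ for all $\phi\in\cE$. It is closed under $\otimes$, so the set of vectors
\[
  \bigl(\log|t^\phi(\omega)|-\log|t(\omega)|\bigr)_{\phi\text{ even}} \: ,\qquad \omega\in\Omega \: ,
\]
is closed under addition. By \eqref{eq:max}, it misses the open negative orthant. So does its convex hull, since a convex combination in the orthant could be perturbed to have rational coefficients and then scaled to have integer ones. A separating hyperplane now provides weights $p_\phi\geq 0$ on the even maps, with sum $1$, such that
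\begin{equation}\label{eq:log}
  \log|t(\omega)| \; \leq \; \sum_\phi p_\phi\log|t^\phi(\omega)| \qquad\text{for all }\omega\in\Omega \: .
\end{equation}

\smallskip
\emph{Step 3: perturbing a case of equality.}
For $z\in\cF\times\cK^r$ and $g\in\cK$, let $T_d=T_d(z,g)$ be the integral $t_M(z)$ with $g$ placed on the arc $d$ instead of the original function. Define $T_{dd'}$ in the same way, with $g$ placed on two arcs $d,d'$ of different edges. Fix an arc $c$, and put
\[
  \alpha_\phi \; = \sum_{d\in\phi^{-1}(c)}T_d \: ,\qquad
  \beta_\phi \; = \sum_{\{d,d'\}\subseteq\phi^{-1}(c)}T_{dd'} \: ,
\]
where $\phi^{-1}(c)$ is the set of arcs mapped to $c$, and the second sum is over its two-element subsets. We claim that for all $z$ and $g$,
\begin{equation}\label{eq:orders}
  \sum_\phi p_\phi\alpha_\phi \; = \; T_c \: ,\qquad \sum_\phi p_\phi\beta_\phi \; \geq \; 0 \: .
\end{equation}
Adding a constant $\delta$ to all the functions in $z$ makes $t_M$ a monic polynomial in $\delta$, which is positive for small $\delta>0$. Thus, by continuity, we may assume that $t_0=t_M(z)>0$, and that $f$ is separated from zero if $\cF=\cH_+$.

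Let $\omega_0$ be the decoration that defines $t_M(z)$, so that $t^\phi(\omega_0)=t_0$ for all $\phi\in\cE$. Obtain $\omega_\eps$ by adding $\eps g$ to the function on the arc $c$, and its transpose on the reverse arc. For small $\eps$ of either sign, $\omega_\eps\in\Omega$ and
\[
  t(\omega_\eps)=t_0+\eps T_c \: ,\qquad
  t^\phi(\omega_\eps)=t_0+\eps\alpha_\phi+\eps^2\beta_\phi+O(\eps^3) \: .
\]
The two sides of \eqref{eq:log} agree at $\eps=0$. Hence their linear terms agree, which is the first part of \eqref{eq:orders}. The quadratic terms give
\[
  2t_0\sum_\phi p_\phi\beta_\phi \; \geq \; \sum_\phi p_\phi\alpha_\phi^2-T_c^2 \; \geq \; 0 \: ,
\]
where the last inequality follows from the first part by convexity. This proves \eqref{eq:orders}.

\smallskip
\emph{Step 4: using the maximality of $M$.}
From now on, fix an even map $\phi$ with $p_\phi>0$. Suppose that $\phi$ sends two unmarked edges to the same edge, and let $c$ be an orientation of that edge. Every arc mapped to $c$ by a member of $\cE$ is unmarked. So the second part of \eqref{eq:orders} is a nonempty sum, with positive coefficients, of densities of markings obtained by appending a pair $(d,d')$ to $M$. By Lemma~\ref{th:dominant}, one of these markings is $\cF$-positive, which contradicts the choice of $M$.

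Therefore, $\phi$ permutes the unmarked edges. As $\phi$ is even, there are no unmarked edges at all if $\cF=\cH$. Thus $r\geq 1$ in either case. Evenness also gives
\begin{equation}\label{eq:collapse}
  \phi(c_i)=\phi(d_i)\in\{c_i,d_i\} \qquad (1\leq i\leq r) \: .
\end{equation}

\smallskip
\emph{Step 5: automorphisms.}
Let $\Gamma$ be the group of bijective members of $\cE$. We show that $\{c_i,d_i\}$ is a $\Gamma$-orbit. Take $c=c_i$ in \eqref{eq:orders}. Under any even map, the preimage of $c$ is either empty or $\{c_i,d_i\}$, so $T_{c_i}=\theta\,(T_{c_i}+T_{d_i})$ for a constant $\theta$. Setting all the functions equal to $1$, we find $\theta=1/2$. Hence $T_{c_i}=T_{d_i}$ identically.

We now use the standard argument by which densities determine a graph (cf.\ \cite[Theorem 5.29]{Lovasz}). Let the intervals $I_v$ have arbitrary positive lengths $\mu_v$ with sum $1$. Construct $z$ as in Step~1 from the decoration equal to $1$ on all arcs, and let $g$ be the indicator of $I_u\times I_v$, where $c_i=(u,v)$. Then $T_{c_i}$ and $T_{d_i}$ are the sums of $\prod_y\mu_{\psi(y)}$ over the maps $\psi\in\cE$ with $\psi(c_i)=c_i$ and with $\psi(d_i)=c_i$, respectively. These homogeneous polynomials of degree $n$ must coincide. The identity map contributes the monomial $\prod_y\mu_y$ to the first one. Hence some $\psi\in\Gamma$ sends $d_i$ to $c_i$.

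\smallskip
\emph{Step 6: the involution.}
If $c_i=(u,v)$ and $d_i=(u',v')$, then $\{u,u'\}$ and $\{v,v'\}$ are $\Gamma$-orbits, possibly singletons. Consider all the two-element vertex orbits which arise in this way. Let $\sigma$ interchange the two vertices of each of them and fix all other vertices. Then $\sigma$ interchanges $c_i$ and $d_i$ for every $i$.

Let $\{u,u'\}$ be one of these two-element orbits. By \eqref{eq:collapse}, $\phi(u)=\phi(u')\in\{u,u'\}$. Put this common value in $L$, and the other vertex in $R$. The vertices $u$ and $u'$ are the tails of the same number $m$ of unmarked arcs. By Step~4, $\phi$ maps these $2m$ arcs injectively to the $m$ unmarked arcs leaving $\phi(u)$, so $m=0$. Thus $\sigma$ fixes both ends of every unmarked edge, and is an automorphism of $G$.

One of the arcs $c_i,d_i$ is fixed by $\phi$, and therefore avoids $R$. The other one is its image under $\sigma$, and avoids $L$. So no edge joins $L$ to $R$, and $\sigma$ is a cut involution. If $\cF=\cH$, then every edge is marked, so $\sigma$ fixes no edge and is stable.
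\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:positive}]
If $G$ has a stable involution, then integrating over the variables in $L$ and $R$ leaves the square of a function of the variables in $F$. The converse is Lemma~\ref{th:main} for $\cF=\cH$ and the empty marking.
\end{proof}

Before applying the main lemma to norms, we record how cut involutions act on twins. A cut involution $\sigma$ of a connected bipartite graph has a fixed vertex, and so preserves the parts. A twin class is \emph{split} by $\sigma$ if it is not contained in one of $L$, $F$, $R$.

\begin{lemma}\label{th:twins}
Let $\sigma$ be a cut involution of a connected bipartite graph $G$. A split class is $\sigma$-invariant, and all its neighbors lie in $F$. If $\sigma$ is stable, then a split class has even size. The automorphism $\sigma^\circ$ induced on $G^\circ$ is the identity or a cut involution, and moves exactly the classes contained in $L$ or in $R$.
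\end{lemma}

\begin{proof}[\bf Proof]
A class that meets $F$ is $\sigma$-invariant. Hence every split class meets both $L$ and $R$. Its neighbors must then lie in $F$, which makes the class invariant. If $F$ is independent, such a class contains no fixed vertex, so its size is even. The last assertion follows.
\end{proof}

\begin{lemma}\label{th:transitive}
Let $G$ be a connected bipartite graph. If $G$ is weakly norming, then its cut involutions generate an edge-transitive group. If $G$ is norming, then so do its stable involutions, and every twin class has size $1$ or even size.
\end{lemma}

\begin{proof}[\bf Proof]
Take $\cF=\cH_+$ in the first case and $\cF=\cH$ in the second. Let $T_{cd}(f,g)$ be the integral with $g$ on the arcs $c,d$ and $f$ on the remaining edges. Consider any partition of $E(G)$ into $m\geq 2$ nonempty sets $E_1,\ldots,E_m$, and say that a pair of arcs is \emph{crossing} if its edges lie in different sets. We claim that
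\begin{equation}\label{eq:cross}
  \sum_{\{c,d\}\text{ crossing}} t_G(f)\,T_{cd}(f,g) \; \geq \; 0 \qquad (f\in\cF,\ g\in\cK) \: .
\end{equation}
By continuity, we may assume that $t_G(f)\neq 0$, and that $f$ is separated from zero if $\cF=\cH_+$. Put $h(x,y)=g(x,y)+g(y,x)$ and $k=|E(G)|$. Let
\[
  P_j(\eps)=1+\alpha_j\eps+\beta_j\eps^2+O(\eps^3)
\]
be the density with $f+\eps h$ on $E_j$ and $f$ elsewhere, divided by $t_G(f)$. Similarly, let $P(\eps)=t_G(f+\eps h)/t_G(f)=1+\alpha\eps+\beta\eps^2+O(\eps^3)$. For small $\eps$ of either sign, Theorem~\ref{th:Holder} gives $0<P_j(\eps)\leq P(\eps)^{|E_j|/k}$. It follows that $\alpha_j=\alpha|E_j|/k$ and $\prod_jP_j(\eps)\leq P(\eps)$. Comparing the quadratic terms, we get
\[
  \beta-\sum_j\beta_j \; \geq \; \sum_{i<j}\alpha_i\alpha_j \; \geq \; 0 \: .
\]
The left-hand side is the sum in \eqref{eq:cross} divided by $t_G(f)^2$, so the claim holds.

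Each term of \eqref{eq:cross} is the density of a marking of the disjoint union of two copies of $G$, with the single pair $(c,d)$ in the first copy. By Lemmas~\ref{th:dominant} and~\ref{th:main}, for some crossing pair the union has a cut involution which sends $c$ to $d$, and which is stable if $\cF=\cH$. It preserves the first copy, so $G$ itself has such an involution. Hence $E_1,\ldots,E_m$ cannot be the orbits of the group in question, and this group is edge-transitive.

Now let $G$ be norming. By transitivity, all twin classes in one part have the same size. Suppose that in the part $B$ this size is $b\geq 2$. Label the vertices of each class in $B$ by $1,\ldots,b$, and let $E_j$ consist of the edges whose end in $B$ has label $j$. Let $f$ be separated from zero. For $x=(x_u)_{u\in A}$ and $v\in B$, put
\[
  D_v(x) \; = \; \int\prod_{u\in\Nb(v)}f(x_u,x_v)\,dx_v \; > \; 0 \: ,
\]
where $\Nb(v)$ is the neighborhood of $v$. For an arc $c$ with an end $v\in B$, let $Q_c(x)$ be the same integral with $g$ placed on $c$, divided by $D_v(x)$. The arcs of a crossing pair have different ends in $B$, so
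\[
  T_{cd}(f,g) \; = \; \int Q_c(x)\,Q_d(x)\prod_{v\in B}D_v(x)\,dx \: .
\]
Let $c'$ be obtained from $c$ by replacing $v$ with one of its twins. Then $\{c,c'\}$ is crossing and $Q_{c'}=Q_c$. By the Cauchy--Schwarz inequality, $|T_{cd}|\leq\max(T_{cc'},T_{dd'})$. The last part of Lemma~\ref{th:dominant} therefore allows us to choose the crossing pair above in the form $\{c,c'\}$. The resulting stable involution interchanges two twins in $B$, so $b$ is even by Lemma~\ref{th:twins}. The part $A$ is treated in the same way.
\end{proof}

It remains to determine the graphs whose cut involutions generate an edge-transitive group. Call a cut involution \emph{elementary} if $L$ induces a connected graph. For any cut involution $\sigma$ and any component $K$ of the graph induced on $L$, the map that agrees with $\sigma$ on $K\cup\sigma(K)$ and fixes all other vertices is an elementary cut involution. We call these maps the \emph{factors} of $\sigma$. Their product is $\sigma$.

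\begin{lemma}\label{th:structure}
Let $G$ be a connected twin-free bipartite graph. Let $\Sigma$ be a set of elementary cut involutions which generates an edge-transitive group $W$ and is closed under conjugation in $W$. Then $W$ can be realized as a finite reflection group whose set of reflections is $\Sigma$. Moreover, there are a set $S$ of simple reflections and an edge of $G$ whose ends have the stabilizers $W_{S_1}$ and $W_{S_2}$, for some $S_1,S_2\subseteq S$. In particular, $G$ is the corresponding reflection graph.
\end{lemma}

\begin{proof}[\bf Proof]
We use induction on $|V(G)|$. If $\Sigma$ is empty, then $G$ is a single edge, so assume otherwise.

For $\sigma\in\Sigma$, let $\lambda_\sigma$ be the largest eigenvalue of the adjacency matrix of the graph induced on $L$. By the Perron--Frobenius theorem, it is simple and has a positive eigenvector. Extend this vector to $\rho_\sigma\in\mathbb{R}^{V(G)}$ by the rule $\sigma\rho_\sigma=-\rho_\sigma$. Then $\rho_\sigma$ is positive on $L$, zero on $F$ and negative on $R$, and it is an eigenvector of $G$ with eigenvalue $\lambda_\sigma$. Let $\lambda$ be the maximum of the $\lambda_\sigma$, and put
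\[
  \Sigma_1=\{\sigma\in\Sigma:\lambda_\sigma=\lambda\} \: ,\qquad
  \Sigma_0=\Sigma\setminus\Sigma_1 \: ,\qquad
  U=\operatorname{span}\{\rho_\sigma:\sigma\in\Sigma_1\} \: .
\]
The space $U$ is $W$-invariant. For $x\in U$ and $\sigma\in\Sigma$, the vector $x-\sigma x$ vanishes on $F$, so its restriction to $L$ satisfies the eigenvalue equation for $\lambda$ in the graph induced on $L$. Hence $x-\sigma x$ is zero if $\sigma\in\Sigma_0$, and is a multiple of $\rho_\sigma$ if $\sigma\in\Sigma_1$. So $\Sigma_0$ acts trivially on $U$, and $\sigma\in\Sigma_1$ acts as the reflection with root $\rho_\sigma$. Let $\overline W$ be the reflection group induced by $W$ on $U$, and let $N$ be the kernel of $W\to\overline W$. By Theorem~\ref{th:Coxeter}(a), every reflection of $\overline W$ comes from $\Sigma_1$.

For a vertex $v$, let $\bar v$ be the orthogonal projection of its indicator vector to $U$. The map $v\mapsto\bar v$ commutes with $W$, and $\langle\bar v,\rho_\sigma\rangle=\rho_\sigma(v)$ for $\sigma\in\Sigma_1$. Thus $\sigma\in\Sigma_1$ fixes $v$ if and only if it fixes $\bar v$, and the two ends of an edge never project to strictly opposite sides of a mirror. Let $[v]$ be the set of vertices $v'$ in the same part as $v$ with $\bar v'=\bar v$. The group $N$ preserves each of these sets.

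Let $\{u,v\}$ be any edge, and let $Z$ be the group generated by the members of $\Sigma_1$ which fix $v$. It fixes $[v]$ pointwise, and by Theorem~\ref{th:Coxeter}(c) it induces the full stabilizer of $\bar v$ in $\overline W$. We claim that
\begin{equation}\label{eq:neighbors}
  \Nb(v') \; = \; Z\cdot\bigl(\Nb(v')\cap[u]\bigr) \qquad\text{for all }v'\in[v] \: .
\end{equation}
Indeed, if $u'\in\Nb(v')$, then some $w\in W$ maps $(u,v)$ to $(u',v')$. As $w$ fixes $\bar v$, some $\zeta\in Z$ acts on $U$ in the same way as $w$, and then $\zeta^{-1}u'\in\Nb(v')\cap[u]$. The reverse inclusion is clear.

Since $G$ is twin-free, \eqref{eq:neighbors} shows that distinct vertices of $[v]$ have distinct neighborhoods in $[u]$. So an element of $N$ that fixes $[u]$ pointwise also fixes $[v]$ pointwise. As $G$ is connected, we conclude that
\begin{equation}\label{eq:faithful}
  N\text{ acts faithfully on each of the sets }[v] \: .
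\end{equation}

Suppose that $\sigma,\sigma'\in\Sigma_1$ induce the same reflection of $U$, and let $v$ be a fixed vertex of $\sigma$. Both involutions fix $[v]$ pointwise, and $\sigma\sigma'\in N$, so $\sigma=\sigma'$ by \eqref{eq:faithful}. This uniqueness has two consequences. First, $N$ commutes with $\Sigma_1$. Second, if $\sigma,\tau\in\Sigma_1$ and $(\sigma\tau)^m\in N$, then $(\sigma\tau)^m=1$. Indeed, $(\sigma\tau)^m\sigma$ is conjugate to $\sigma$ or to $\tau$, so it belongs to $\Sigma_1$, and it acts on $U$ as $\sigma$ does. By Theorem~\ref{th:Coxeter}(b), the members of $\Sigma_1$ that induce simple reflections generate a group $W'$ which maps isomorphically onto $\overline W$. By Theorem~\ref{th:Coxeter}(a) and uniqueness, $W'$ contains $\Sigma_1$. Therefore, $W=W'\times N$, and $N$ is generated by $\Sigma_0$.

Fix an edge $\{u,v\}$. A closed chamber containing $\bar u+\bar v$ contains both $\bar u$ and $\bar v$, because no mirror strictly separates them. Take it as the fundamental chamber of $W'$, with simple reflections $S'$. The stabilizers of $\bar u$ and $\bar v$ in $W'$ are then of the form $W'_{S'_1}$ and $W'_{S'_2}$, and they fix pointwise the sets $[u]$ and $[v]$, respectively.

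Let $G_0$ be the subgraph induced on $[u]\cup[v]$. It is twin-free by \eqref{eq:neighbors}. It is smaller than $G$, since a member of $\Sigma_1$ moves some vertex $y$ out of $[y]$. The rule $\pi(wy)=y$, for $w\in W'$ and $y\in V(G_0)$, gives a well-defined map $\pi:V(G)\to V(G_0)$, which commutes with $N$ and is the identity on $G_0$. Every edge of $G$ has the form $\{w\nu u,w\nu v\}$ with $w\in W'$, $\nu\in N$, and $\pi$ sends it to the edge $\{\nu u,\nu v\}$. Hence $G_0$ is connected, and $N$ is transitive on its edges. By \eqref{eq:faithful}, $N$ acts on $G_0$ faithfully, so each $\tau\in\Sigma_0$ restricts to a cut involution of $G_0$. The set of vertices moved by this restriction is the image under $\pi$ of the set moved by $\tau$. It therefore induces at most two components, and the restriction is elementary.

By induction, $N$ is a reflection group with the set of reflections $\Sigma_0$ and simple reflections $S''$, and the ends $u_0\in[u]$, $v_0\in[v]$ of some edge have stabilizers $N_{S''_1}$ and $N_{S''_2}$. Then $W=W'\times N$ is a reflection group on the direct sum of the two spaces, with reflections $\Sigma$ and simple reflections $S'\cup S''$. The stabilizers of $u_0$ and $v_0$ in $W$ are generated by $S'_1\cup S''_1$ and by $S'_2\cup S''_2$. Finally, $W$ preserves the parts and is edge-transitive, so $G$ is the coset graph of these two stabilizers.
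\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:weak}]
Lemma~\ref{th:transitive} shows that (i) implies (ii), and Theorem~\ref{th:CL} shows that (iii) implies (i). Assume (ii). Then $G=G^\circ[a,b]$ for some $a$ and $b$. By Lemma~\ref{th:twins}, the elementary cut involutions of $G^\circ$ generate an edge-transitive group $W$. By Lemma~\ref{th:structure}, $G^\circ$ is a reflection graph for some $W_{S_1},W_{S_2}\leq W$. Hence $G$ is the reflection graph of $W\times\Sym(a)\times\Sym(b)$ with the subgroups
\[
  W_{S_1}\times\Sym(a-1)\times\Sym(b) \qquad\text{and}\qquad W_{S_2}\times\Sym(a)\times\Sym(b-1) \: .
\]

A disjoint union of $m$ copies of a reflection graph is again a reflection graph: multiply the group by $\Sym(m)$ and both subgroups by $\Sym(m-1)$. So the last assertion follows from Theorems~\ref{th:components} and~\ref{th:CL}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:norming}]
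By Lemma~\ref{th:transitive}, (i) implies (ii).

\smallskip
Assume (ii). Then $G=G^\circ[a,b]$, where each of $a,b$ is $1$ or even. Let $\Sigma$ be the set of all factors of the involutions $\sigma^\circ\neq 1$, where $\sigma$ runs over the stable involutions of $G$. Every automorphism of $G^\circ$ that preserves the parts lifts to $G$, so $\Sigma$ is closed under conjugation by such automorphisms. Lemma~\ref{th:structure} applies, and gives $W$, $S$, and an edge $\{u,v\}$ of $G^\circ$ with stabilizers $W_{S_1}$ and $W_{S_2}$. Here $u$ is a class of size $a$, and $v$ is a class of size $b$. As $G^\circ$ is connected, $S=S_1\cup S_2$. Put $J=S_1\cap S_2$. By the components of a subset of $S$ we mean its components in the Coxeter diagram.

Let $C$ be a component of $J$, and take $s\in C$. Then $s$ is a factor of $\sigma^\circ$ for some stable involution $\sigma$ of $G$, with partition $L\cup F\cup R$. Call a vertex of $G^\circ$ a \emph{border vertex} if it is fixed by $s$ and has a neighbor moved by $s$. Such a vertex is adjacent to a class in $L$ and to a class in $R$, so it is a class contained in $F$. Both $u$ and $v$ are fixed by $s$. Since $F$ is independent, they are not both border vertices.

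Suppose that $v$ is not a border vertex. Then $s$ fixes $wu$ for every $w\in W_{S_2}$, so all conjugates of $s$ in $W_{S_2}$ lie in $W_{S_1}\cap W_{S_2}=W_J$. The roots of these conjugates therefore lie in the span of the simple roots of $J$. By Theorem~\ref{th:Coxeter}(d), they span the same space as the simple roots of the component of $S_2$ containing $s$. So this component lies in $J$, that is, $C$ is a component of $S_2$. In the same way, if $u$ is not a border vertex, then $C$ is a component of $S_1$. The set $C$ cannot be a component of both $S_1$ and $S_2$, for then $W_C$ would be a normal subgroup of $W$ fixing an edge, and would act trivially.

Thus $C$ is a component of exactly one of $S_1,S_2$. Say it is a component of $S_2$, so that $u$ is a border vertex. The neighbors of $v$ are the vertices $wu$ with $w\in W_{S_2\setminus C}$. These elements $w$ commute with $s$, so all neighbors of $v$ are border vertices and are contained in $F$. It follows that the class $v$ is $\sigma$-invariant and has no fixed vertex, so $b$ is even. Symmetrically, if $C$ is a component of $S_1$, then $a$ is even.

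We have obtained a partition $J=J_1\cup J_2$, where $J_i$ is a union of components of $S_i$, and $W_J=W_{J_1}\times W_{J_2}$. Put $a^*=|W_{J_1}|$ and $b^*=|W_{J_2}|$. If $a^*>1$, then both $a^*$ and $a$ are even, and the same holds for $b^*$ and $b$. Let $G^*$ be the stable reflection graph defined by the disjoint sets $S_1\setminus J_1$ and $S_2\setminus J_2$. The natural map of cosets is a homomorphism $G^*\to G^\circ$, with fibers of size $a^*$ over the first part and $b^*$ over the second. Also,
\[
  |E(G^*)| \; = \; |W| \; = \; a^*b^*\,|W|/|W_J| \; = \; a^*b^*\,|E(G^\circ)| \: .
\]
Hence $G^*=G^\circ[a^*,b^*]$. If $a^*=1$ and $a$ is even, multiply $W$ by a group of order two, and add the new reflection to the second of the two sets. This doubles $a^*$ and keeps the graph stable. Do the same for $b^*$ if necessary. This proves (iii).

\smallskip
Assume (iii). We adapt the folding argument of Conlon and Lee \cite{CL}. For a stable involution $\sigma$, let the \emph{folding map} $\sigma^+$ agree with $\sigma$ on $R$ and fix all other vertices. Define $\sigma^-$ by exchanging the roles of $L$ and $R$. We first show that some composition of folding maps sends $G$ to a single edge.

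Let $G^*=G^\circ[a^*,b^*]$ be the given stable reflection graph. By Theorem~\ref{th:Coxeter}(c), its parts can be identified with the orbits of two points of the closed fundamental chamber, so that every edge lies in a closed chamber. The group acts freely on the edges. Thus each simple reflection $s$ is a stable involution of $G^*$, with $L$ and $R$ on the positive and negative sides of its mirror. The maps $s^+$ fix the vertices in the closed fundamental chamber. Any other vertex is moved by some $s^+$, and this increases its inner product with a fixed interior point of the chamber. Hence a composition of the maps $s^+$ sends all vertices into the closed chamber, that is, onto one edge.

Each $s$ gives a stable involution $\sigma$ of $G$, as follows. Number the vertices in every twin class of $G$. On the classes that $s$ moves, let $\sigma$ act as $s^\circ$ and preserve the numbers. Let $\sigma$ fix pointwise the classes that $s$ fixes pointwise. A class split by $s$ has even size in $G^*$, and so in $G$. Pair up its vertices, let $\sigma$ interchange each pair, and put one vertex of each pair in $L$ and the other in $R$. By Lemma~\ref{th:twins}, all neighbors of such a class are fixed, so $\sigma$ is indeed a stable involution. The maps $\sigma^+$ and $s^+$ act on the twin classes in the same way. Therefore, a composition of folding maps sends $G$ into the union of two adjacent classes. If the image still contains two twins, then all classes in their part have even size. Pair up the vertices within each of these classes so that the two twins form a pair, and fix the other part. This is a stable involution whose folding map makes the image smaller. Repeating this, we arrive at a single edge.

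Now let $h_1,h_2\in\cH$. For $\chi:E(G)\to\{1,2\}$, let $t(\chi)$ be the density with $h_{\chi(e)}$ on each edge $e$. For a stable involution $\sigma$, the Cauchy--Schwarz inequality gives
\[
  t(\chi)^2 \; \leq \; t(\chi\circ\sigma^+)\,t(\chi\circ\sigma^-) \: .
\]
So if $\chi$ maximizes $|t(\chi)|$, then $\chi\circ\sigma^+$ does too. It follows that the maximum is attained at a constant $\chi$. Expanding by multilinearity, we get
\[
  |t_G(\theta h_1+(1-\theta)h_2)| \; \leq \; \max\bigl(|t_G(h_1)|,|t_G(h_2)|\bigr) \qquad (0\leq\theta\leq 1) \: .
\]
Thus the absolutely homogeneous functional $|t_G(h)|^{1/|E(G)|}$ has a convex unit ball, and is a semi-norm. This proves (i).
\end{proof}

We finish with the two counterexamples. Let $K_m^{(b)}$ be the graph obtained from $K_m$ by replacing every edge with $b$ internally disjoint paths of length two.

The graph $K_3^{(3)}$ has twin classes of size $3$, so it is not norming. However, its stable involutions generate an edge-transitive group. Indeed, if $i,j,l$ are the original vertices in any order, we may interchange $i$ and $j$, fix $l$ and the three midpoints between $i$ and $j$, and match the midpoints between $i$ and $l$ with those between $j$ and $l$ arbitrarily. So the condition in \cite[Conjecture 6.3]{CL} is necessary but not sufficient.

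The stable reflection graph of $\Sym(5)$ with $S_1=\{(12),(23),(34)\}$ and $S_2=\{(45)\}$ is $K_5^{(6)}$. By Theorem~\ref{th:norming}, $G=K_5^{(2)}$ is norming. Its semi-norm is in fact a norm: placing $h$ on a $4$-cycle and $1$ elsewhere in Theorem~\ref{th:Holder}, we see that it is at least $t_{C_4}(h)^{1/4}$. If $G$ were a stable reflection graph, the group would have order $|E(G)|=40$. By the classification of finite reflection groups \cite[Chapter 2]{Humphreys}, such a group is the product of a dihedral group and at most two groups of order two. The factors of order two only create twins, so $G^\circ$ would be a cycle or an edge. But $G^\circ$ is the subdivision of $K_5$. So $K_5^{(2)}$ disproves Conlon's conjecture. For connected twin-free graphs, Theorem~\ref{th:norming} shows that both conjectures are true as stated.

\end{document}
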